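\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }

\begin{document}

\title[Riesz transforms and changes of K\"ahler metric]{Riesz transforms and Hardy spaces under bounded changes of K\"ahler metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $1<p<4$, the $L^p$ boundedness of the Riesz transform and the $L^p$ gradient estimates for the heat semigroup are preserved when a complete K\"ahler metric is replaced by any uniformly equivalent K\"ahler metric. No curvature, volume or smallness assumption is needed. The exponent $4$ is optimal in every complex dimension $n\geq2$. In particular, on a complete non-compact K\"ahler manifold of such a dimension with non-negative Ricci curvature, the equality $H^p=L^p$ for exact $1$-forms, $p>2$, holds for all equivalent K\"ahler metrics if and only if $p\leq4$.
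\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Riesz transform $d\Delta^{-1/2}$ of a complete Riemannian manifold, that is, the inequality
\begin{equation}\label{R}\tag{$R_p$}
\|du\|_p\leq C\|\Delta^{1/2}u\|_p .
\end{equation}
For $1<p\leq2$, Coulhon and Duong \cite{CD1} proved it under volume doubling and a Gaussian upper bound, and Chen, Jiang, Li and Li \cite{CJLL} recently showed that it always holds. For $p>2$ it can fail, and it is tied to two other properties. One is the gradient estimate
\begin{equation}\label{G}\tag{$\nabla_p$}
\|d\,e^{-t^2\Delta}\|_{p\to p}\leq\frac Ct,\qquad t>0 .
\end{equation}
The other is the equality $H^p=L^p$, where $H^p$ is the Hardy space of exact $1$-forms of Auscher, McIntosh and Russ \cite{AMR}. Under doubling and the scaled Poincar\'e inequalities, the three properties, each required on an interval $(2,p_0)$, are equivalent. This is due to Auscher, Coulhon, Duong and Hofmann \cite{ACDH} and to Devyver \cite{D}. As Devyver stresses, the hard question is then to find geometric conditions under which they hold.

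The main known conditions involve the Ricci curvature \cite{B,Ca,CDS}, a domination property of the heat semigroup \cite{CDLY}, a conical structure \cite{L} or a group action \cite{Du}. A basic obstacle to going further is instability. Call two metrics \emph{equivalent} if, for some constant $K$,
\begin{equation}\label{K}
K^{-1}h\leq g\leq Kh .
\end{equation}
For every $p>2$, an example going back to Meyers \cite{M} gives a metric equivalent to the Euclidean one for which \eqref{R} fails; see \cite[Proposition 1.1]{JL}. Accordingly, the existing stability theorems require $g-h$ to be small in some sense. Coulhon and Dungey \cite{CDu} assume that it lies in some $L^q$, $q<\infty$. Jiang and Lin \cite{JL} assume that its averages over large balls decay like a power of the radius, together with doubling, Gaussian bounds and the boundedness of the local Riesz transform of $g$. This suggests the following question.

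\begin{Prob}
Is there a natural class of metrics within which \eqref{R}, for a fixed $p>2$, survives every bounded change of metric?
\end{Prob}

We show that the K\"ahler metrics on a given complex manifold form such a class, and we find the optimal exponent.

\begin{Thm}[Main result]\label{main}
Let $g$ and $h$ be equivalent complete K\"ahler metrics on a connected complex manifold $M$ of complex dimension $n$.
\begin{enumerate}
\item For $1<p<4$, one has $\|\Delta_g^{1/2}u\|_p\simeq\|\Delta_h^{1/2}u\|_p$. Each of the properties \eqref{R} and \eqref{G} holds for $g$ if and only if it holds for $h$.
\item Assume that $h$ satisfies $(\nabla_q)$ for some $q\in(4,\infty)$, or that $h$ satisfies doubling and the scaled Poincar\'e inequalities. Then there is $\varepsilon>0$ such that the conclusions of {\rm(1)} hold for $1<p<4+\varepsilon$.
\item If $M$ is non-compact and $n\geq2$, then for every $h$ and every $p>4$, the metric $g$ can be chosen so that \eqref{R} and \eqref{G} fail.
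\end{enumerate}
\end{Thm}

\begin{Rem}
Let $p_*(g)$ be the supremum of the exponents for which $g$ satisfies \eqref{R}. By (1) and (2), either $p_*(g)=p_*(h)\leq4$, or both numbers exceed $4$. It is essential that the complex structure be the same for $g$ and $h$: each of Meyers' metrics on $\R^2$ is K\"ahler for its own complex structure.
\end{Rem}

Theorem \ref{main} yields a geometric condition for the gradient estimates in which no derivative of the metric $g$ appears.

\begin{Cor}\label{ricci}
Let $(M,h)$ be a connected, complete, non-compact K\"ahler manifold with non-negative Ricci curvature and $n\geq2$. For $2<p<\infty$, the following are equivalent:
\begin{enumerate}
\item $p\leq4$;
\item every K\"ahler metric equivalent to $h$ satisfies $H^p=L^p$;
\item every K\"ahler metric equivalent to $h$ satisfies \eqref{R};
\item every K\"ahler metric equivalent to $h$ satisfies \eqref{G}.
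\end{enumerate}
\end{Cor}

For instance, if $\varphi\in C^\infty(\CC^n,\R)$ and $K^{-1}I\leq(\varphi_{j\bar k})\leq KI$, the metric $(\varphi_{j\bar k})$ has a Riesz transform bounded on $L^4$, however large $K$ is. Theorem \ref{main} also applies far from the doubling setting. It gives \eqref{R} for $1<p\leq4$ for every K\"ahler metric equivalent to one whose Riesz transform is bounded for all $p$, such as the complex hyperbolic metric. We know of no earlier stability result for \eqref{R} in a range of $p>2$ that is independent of $K$ and needs no smallness or regularity of $g-h$. One borderline case is left open here.

\begin{Prob}
Is $(R_4)$ invariant when neither hypothesis of Theorem \ref{main}{\rm(2)} is satisfied?
\end{Prob}

The proof starts from the classical identity $\|dd^cu\|_2=\|\Delta u\|_2$. The operator $dd^c$ does not depend on the metric, so $\Delta_g$ and $\Delta_h$ have the same domain in $L^2$. The exponent $4$ lies halfway between two derivatives in $L^2$ and no derivative in $L^\infty$. For $p$ close to $1$ we use the obstacle method of Ouyang, Spector and Stockdale \cite{OSS} and of \cite{CJLL}. The most delicate point is to cross the exponent $4$ without doubling, since Gehring's lemma and the De Giorgi--Nash theorem are then unavailable. We do this by a hole-filling argument in the frequency variable.

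Section 2 fixes the notation and recalls some facts on square functions and Hardy spaces. Section 3 states four more precise theorems and deduces Theorem \ref{main} and Corollary \ref{ricci} from them. These theorems are proved in Sections 4 to 7. The Appendix contains a decomposition lemma.

\section{Preliminaries}

\subsection{Notations and definitions}

All manifolds are connected, and all metrics are smooth and complete. We write $\mu$ for the Riemannian measure and $\Delta=d^\star d$. This operator is essentially self-adjoint on $C_0^\infty(M)$ \cite{Str}. Its domain in $L^2$ is denoted by $\D$, and its kernel consists of the constants that lie in $L^2$. We require \eqref{R} for all $u\in\D$, which is equivalent to the $L^p$ boundedness of $d\Delta^{-1/2}$. Norms may be infinite, and $A\simeq B$ means $C^{-1}A\leq B\leq CA$. Equivalent metrics define equivalent $L^p$ norms on functions and forms, and we do not distinguish between these.

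The heat semigroup is bounded analytic on $L^p$ for $1<p<\infty$ \cite{St}, so that
\begin{equation}\label{analytic}
\|\Delta^ae^{-\tau\Delta}\|_{p\to p}\leq C\tau^{-a},\qquad a\geq0,\ \tau>0 .
\end{equation}
In particular \eqref{R} implies \eqref{G}. For $1<p\leq2$, \eqref{G} holds on every complete manifold \cite{CD2,CJLL}.

\begin{Lem}\label{gradlem}
Let $1<p<\infty$ and $1<s\leq2$. Then \eqref{G} is equivalent to
\begin{equation}\label{mult}
\|du\|_p\leq C\left(t^{-1}\|u\|_p+t^{s-1}\|\Delta^{s/2}u\|_p\right),\qquad u\in\D,\ t>0 .
\end{equation}
\end{Lem}

\begin{proof}
To obtain \eqref{G}, apply \eqref{mult} to $u=e^{-t^2\Delta}f$ and use \eqref{analytic}. Conversely, write
$$du=d\,e^{-t^2\Delta}u+\int_0^{t^2}\big(d\,e^{-\tau\Delta/2}\big)\big(\Delta^{1-s/2}e^{-\tau\Delta/2}\big)\Delta^{s/2}u\,d\tau .$$
The integrand has $L^p$ norm at most $C\tau^{(s-3)/2}\|\Delta^{s/2}u\|_p$.
\end{proof}

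Doubling and the scaled Poincar\'e inequalities state that, for every ball $B$ of radius $r$ and every smooth $f$ with mean $f_B$ on $B$,
\begin{equation}\label{DP}\tag{DP}
\mu(2B)\leq C\mu(B),\qquad\int_B|f-f_B|^2\leq Cr^2\int_B|df|^2 .
\end{equation}
The following facts can be found in \cite[Chapter 5]{SC}. Condition \eqref{DP} holds when the Ricci curvature is non-negative, and it passes to equivalent metrics. It implies that the heat kernel $p_\tau$ has total mass $1$, a Gaussian upper bound and H\"older regularity. Hence, for some $\alpha\in(0,1)$,
\begin{gather}
\int_Mp_\tau(x,y)\operatorname{dist}(x,y)^\alpha\,d\mu(y)\leq C\tau^{\alpha/2},\label{moment}\\
|e^{-\tau\Delta}f(x)-e^{-\tau\Delta}f(y)|\leq C\tau^{-\alpha/2}\operatorname{dist}(x,y)^\alpha\|f\|_\infty .\label{holder}
\end{gather}

On a complex manifold we put $d^c=i(\bar\partial-\partial)$. If $\omega$ is a K\"ahler form and $\Lambda$ denotes the trace with respect to $\omega$, then
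\begin{equation}\label{trace}
\Delta u=-\Lambda\,dd^cu .
\end{equation}

\subsection{Resolvents and square functions}

For $t>0$, let
$$P_t=(I+t^2\Delta)^{-1}=\int_0^\infty e^{-\sigma}e^{-\sigma t^2\Delta}\,d\sigma,\qquad Q_t=I-P_t=t^2\Delta P_t .$$
A superscript will indicate the metric. The operator $P_t$ is a positive contraction on every $L^p$, and \eqref{G} implies $\|dP_t\|_{p\to p}\leq C/t$. Differentiating $P_t$ and $t^{-2}Q_t$ with respect to $t$ gives
\begin{equation}\label{repro}
P_a-P_b=2\int_a^bP_tQ_t\,\frac{dt}t,\qquad t^{-2}Q_t=2\int_t^\infty r^{-2}Q_r^2\,\frac{dr}r .
\end{equation}
We will also use the identity
\begin{equation}\label{swap}
Q_tP_r=(t/r)^2P_tQ_r .
\end{equation}
For a measurable family $F=(F_t)_{t>0}$ of functions on $M$, set
$$\|F_t\|_{p,r}=\Big\|\Big(\int_0^\infty|F_t|^r\,\frac{dt}t\Big)^{1/r}\Big\|_p .$$
The Riesz--Thorin theorem holds for these mixed norms \cite{BP}. The next two lemmas are standard, and their constants do not depend on the manifold.

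\begin{Lem}\label{stein}
For $1<p,r<\infty$ and $\lambda>0$, one has $\|P_{\lambda t}F_t\|_{p,r}\leq C_p\|F_t\|_{p,r}$.
\end{Lem}

\begin{proof}
The maximal operator $f\mapsto\sup_tP_t|f|$ is bounded on $L^p$ for $1<p<\infty$ \cite{St}. By positivity, this gives the inequality for $r=\infty$. Duality gives it for $r=1$, and we interpolate.
\end{proof}

\begin{Lem}\label{LP}
For $1<p<\infty$, $0<s<2$ and $u\in\D$, one has
$$\|\Delta^{s/2}u\|_p\simeq\|t^{-s}Q_tu\|_{p,2}.$$
\end{Lem}

\begin{proof}
We have $t^{-s}Q_tu=\psi(t^2\Delta)f$, with $f=\Delta^{s/2}u$ and $\psi(z)=z^{1-s/2}/(1+z)$. The operator $\Delta$ has a bounded $H^\infty$ calculus on $L^p$ \cite{Co}. By \cite[Section 6]{CDMY}, it follows that $\|\psi(t^2\Delta)f\|_{p,2}\leq C\|f\|_p$. Since $f\perp\ker\Delta$, the spectral theorem gives
$$\langle f,\phi\rangle=c\int_0^\infty\langle\psi(t^2\Delta)f,\psi(t^2\Delta)\phi\rangle\,\frac{dt}t,\qquad\phi\in L^2\cap L^{p'} .$$
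The opposite inequality follows from the first one for $p'$.
\end{proof}

\subsection{Hardy spaces}

Assume that $M$ is non-compact and satisfies \eqref{DP}. Then $M$ has infinite volume, and $d\Delta^{-1/2}$ is an isometry from $L^2$ onto the closure $H^2_{1,d}$ of $dC_0^\infty(M)$ in $L^2$. The Hardy space $H^p_{1,d}$ of \cite{AMR} is the completion of the set of forms in $H^2_{1,d}$ whose conical square function lies in $L^p$. We need only two facts about it.

First, $d\Delta^{-1/2}$ is an isomorphism from the Hardy space of functions onto $H^p_{1,d}$ \cite[Section 5]{AMR}. Under Gaussian upper bounds, the former space is $L^p$ \cite[Section 9]{HLMMY}. Thus
\begin{equation}\label{hardynorm}
\|d\Delta^{-1/2}f\|_{H^p_{1,d}}\simeq\|f\|_p,\qquad f\in L^2,\ 1<p<\infty .
\end{equation}

Second, write $H^p=L^p$ when $H^p_{1,d}$ coincides, with equivalent norms, with the closure in $L^p$ of the exact forms in $L^2\cap L^p$. By \cite[Corollary 3.3]{D}, this holds for all $p\in(2,p_0)$ if and only if \eqref{R} does.

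\section{Our results}

Our first result is a Calder\'on--Zygmund inequality for the complex Hessian, valid on every complete K\"ahler manifold. Its $L^2$ case is classical.

\begin{Thm}\label{CZ}
Let $M$ be a complete K\"ahler manifold. There is a contraction $\B$ from $L^2$ to the space of $L^2$ two-forms such that $\B\Delta u=dd^cu$ for all $u\in\D$, and
$$\mu\{|\B f|>\lambda\}\leq\frac2\lambda\|f\|_1$$
for all real $f\in L^1\cap L^2$ and $\lambda>0$. Consequently $\|\B\|_{p\to p}\leq C_p$ for $1<p\leq2$.
\end{Thm}

From now on, $g$ and $h$ are complete K\"ahler metrics on the same complex manifold, and they satisfy \eqref{K}.

\begin{Thm}\label{sobolev}
The operators $\Delta_g$ and $\Delta_h$ have the same domain $\D$. If $1<p<\infty$, $0<s\leq2$ and $sp<4$, then
\begin{equation}\label{E}
\|\Delta_g^{s/2}u\|_p\simeq\|\Delta_h^{s/2}u\|_p,\qquad u\in\D,
\end{equation}
with constants depending only on $n$, $K$, $s$ and $p$.
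\end{Thm}

For comparison, consider equivalent Riemannian metrics satisfying \eqref{DP}. For them, \eqref{E} holds for small $s$ by the characterization of Sobolev norms in \cite{BCF}. For $s=1$ it can fail at any given $p>2$, by Meyers' example.

\begin{Thm}\label{beyond}
Assume that $h$ satisfies $(\nabla_q)$ for some $q\in(4,\infty)$, or that $h$ satisfies \eqref{DP}. Then there are $p_1>4$ and $s_1\in(1,2)$ such that \eqref{E} holds for $1<p\leq p_1$ and $0<s\leq s_1$.
\end{Thm}

\begin{Thm}\label{sharp}
Let $(M,h)$ be a complete, non-compact K\"ahler manifold with $n\geq2$, and let $4<p<\infty$. Then \eqref{G} fails for some K\"ahler metric $g$ equivalent to $h$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p<4$ in case (1), and $p<p_1$ in case (2). By Theorems \ref{sobolev} and \ref{beyond}, \eqref{E} holds for $s=1$ and for some $s\in(1,2)$. The first equivalence transfers \eqref{R} from one metric to the other. The second transfers \eqref{mult}, hence \eqref{G} by Lemma \ref{gradlem}. Part (3) follows from Theorem \ref{sharp}, since \eqref{R} implies \eqref{G}.
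\end{proof}

\begin{proof}[Proof of Corollary \ref{ricci}]
By Bakry's theorem \cite{B}, $h$ satisfies \eqref{R} for all $p\in(1,\infty)$. An equivalent K\"ahler metric $g$ satisfies \eqref{DP}. By Theorem \ref{main}(2), it also satisfies \eqref{R} for $p<4+\varepsilon$. The theorem of Devyver recalled in Section 2.3 now gives $H^p=L^p$ for $2<p\leq4$. So (1) implies (2). Next, (2) implies (3) by \eqref{hardynorm}, and (3) implies (4). Finally, (4) implies (1) by Theorem \ref{sharp}.
\end{proof}

The Hardy space itself is an invariant, even when it differs from $L^p$.

\begin{Cor}\label{hardy}
If $M$ is non-compact and $h$ satisfies \eqref{DP}, then $H^p_{1,d}(g)=H^p_{1,d}(h)$ for $1<p\leq4$, with equivalent norms.
\end{Cor}

\begin{proof}
The space $H^2_{1,d}$ is the same for both metrics. Write an element of it as $\xi=d\Delta_g^{-1/2}f=d\Delta_h^{-1/2}f'$, and put
$$u_k=\Delta_g^{-1/2}(P^g_{1/k}-P^g_k)f\in\D .$$
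Then $du_k\to\xi$ in $L^2$, so $\Delta_h^{1/2}u_k\to f'$ in $L^2$. Theorem \ref{beyond} gives $\|\Delta_h^{1/2}u_k\|_p\leq C\|f\|_p$, and therefore $\|f'\|_p\leq C\|f\|_p$ by Fatou's lemma. We conclude by symmetry and \eqref{hardynorm}.
\end{proof}

\section{Proof of Theorem \ref{CZ}}

We follow the scheme of \cite{OSS,CJLL}, applied here to an operator of order two. It rests on the following case of \cite[Theorem 1.3]{CJLL}, of which the Appendix gives a short proof.

\begin{Lem}\label{obstacle}
Let $\varepsilon,\lambda>0$ and let $f\in L^1\cap L^2$ be real. Then $f=(\Delta+\varepsilon)v+b$, where
$$v\in\D,\qquad|b|\leq\lambda,\qquad\|b\|_1\leq\|f\|_1,\qquad\mu\{v\neq0\}\leq\lambda^{-1}\|f\|_1 .$$
\end{Lem}

\begin{proof}[Proof of Theorem \ref{CZ}]
Let $u\in C_0^\infty(M)$ be real, and let $\kappa_1,\dots,\kappa_n$ be the eigenvalues of $dd^cu$ with respect to $\omega$. Then $\Delta u=-\sum\kappa_j$ and $|dd^cu|^2=\sum\kappa_j^2$. If $n=1$, this gives $|dd^cu|=|\Delta u|$. If $n\geq2$, then
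$$\big((\Delta u)^2-|dd^cu|^2\big)\,d\mu=2\sum_{j<k}\kappa_j\kappa_k\,d\mu=(dd^cu)^2\wedge\frac{\omega^{n-2}}{(n-2)!}.$$
Since $d\omega=0$, the last form is the differential of a compactly supported form. In both cases,
\begin{equation}\label{identity}
\|dd^cu\|_2=\|\Delta u\|_2 .
\end{equation}
This extends to complex $u$, and to all $u\in\D$ by density. Define $\B\Delta u=dd^cu$, extend $\B$ by continuity to $(\ker\Delta)^\perp$, and set $\B=0$ on $\ker\Delta$.

Put $\B_\varepsilon=dd^c(\Delta+\varepsilon)^{-1}=\B\Delta(\Delta+\varepsilon)^{-1}$. This is a contraction on $L^2$. With the decomposition of Lemma \ref{obstacle}, we have $\B_\varepsilon f=dd^cv+\B_\varepsilon b$. By elliptic regularity $v\in W^{2,2}_{\rm loc}$, so $dd^cv=0$ almost everywhere on $\{v=0\}$. Hence
$$\mu\{|\B_\varepsilon f|>\lambda\}\leq\mu\{v\neq0\}+\lambda^{-2}\|b\|_2^2\leq\frac2\lambda\|f\|_1 .$$
As $\varepsilon\to0$, $\B_\varepsilon f\to\B f$ in $L^2$, and the same bound follows for $\B f$. The Marcinkiewicz theorem gives the $L^p$ estimate.
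\end{proof}

\section{Proof of Theorem \ref{sobolev}}

By \eqref{trace} and \eqref{K}, we have $|\Delta_hu|\leq C|dd^cu|_g$. Together with \eqref{identity} and symmetry, this shows that the graph norms of $\Delta_g$ and $\Delta_h$ are equivalent on $C_0^\infty(M)$. So the two operators have the same domain $\D$. By Theorem \ref{CZ}, the operator $W=-\Lambda_h\B_g$ is bounded on $L^p$ for $1<p\leq2$, and
\begin{equation}\label{W}
\Delta_hu=W\Delta_gu,\qquad u\in\D .
\end{equation}
It follows that
\begin{equation}\label{factor}
Q^h_{\lambda t}P^g_t=\lambda^2P^h_{\lambda t}\,W\,Q^g_t,\qquad\lambda,t>0 .
\end{equation}

The operator on the left measures the high frequencies, for $h$, of a function that is smooth at scale $t$ for $g$. We record how fast it decays as $\lambda\to0$. Let $\T$ be the set of triples $(\frac1p,\frac1r,\gamma)\in(0,1)^2\times[0,\infty)$ for which there is a constant $C$ such that
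\begin{equation}\label{T}
\|Q^h_{\lambda t}P^g_tF_t\|_{p,r}\leq C\lambda^\gamma\|F_t\|_{p,r}
\end{equation}
for all $F$ and all $\lambda\in(0,1]$. A triple remains in $\T$ when $\gamma$ is decreased.

\begin{Pro}\label{convex}
The set $\T$ is convex and has the following properties.
\begin{enumerate}
\item It contains $(\frac1p,\frac1r,0)$ for $1<p,r<\infty$.
\item It contains $(\frac1p,\frac12,2)$ for $1<p\leq2$.
\item If it contains $(\frac1p,\frac12,\gamma)$ and $0<s<\min(\gamma,2)$, then
$$\|\Delta_h^{s/2}u\|_p\leq C\|\Delta_g^{s/2}u\|_p,\qquad u\in\D .$$
\end{enumerate}
\end{Pro}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{sobolev}]
By symmetry, it is enough to prove one of the two inequalities in \eqref{E}. If $s=2$, then $p<2$, and the inequality follows from \eqref{W}. If $s<2$ and $p\leq2$, it follows from (2) and (3). If $p>2$, take $q>p$ and consider the segment from $(\frac12,\frac12,2)$ to $(\frac1q,\frac12,0)$. It contains a point $(\frac1p,\frac12,\gamma)$, and $\gamma\to4/p$ as $q\to\infty$. For large $q$ we have $\gamma>s$, and (3) applies.
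\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Convexity follows from the Riesz--Thorin theorem, applied for each fixed $\lambda$. By Lemma \ref{stein}, \eqref{T} holds with $\gamma=0$ for all $\lambda>0$, which gives (1). For $1<p\leq2$, the operator $W$ is bounded on $L^p$. By the Marcinkiewicz--Zygmund theorem it is also bounded for the norm $\|\cdot\|_{p,2}$. So (2) follows from \eqref{factor} and Lemma \ref{stein}.

To prove (3), put $F_\tau=\tau^{-s}Q^g_\tau u$. By \eqref{repro},
$$u=c+2\int_0^\infty\tau^sP^g_\tau F_\tau\,\frac{d\tau}\tau\qquad\text{in }L^2,$$
where $c\in\ker\Delta_g=\ker\Delta_h$. Apply $t^{-s}Q^h_t$ and substitute $\tau=t/\lambda$. This gives
$$|t^{-s}Q^h_tu|\leq2\int_0^\infty\lambda^{-s}\,\big|Q^h_tP^g_{t/\lambda}F_{t/\lambda}\big|\,\frac{d\lambda}\lambda$$
almost everywhere. The measure $dt/t$ is invariant under dilations, so Minkowski's inequality yields
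$$\|t^{-s}Q^h_tu\|_{p,2}\leq C\int_0^\infty\lambda^{-s}\min(\lambda^\gamma,1)\,\frac{d\lambda}\lambda\;\|F_t\|_{p,2}.$$
The integral converges because $0<s<\gamma$. We conclude by applying Lemma \ref{LP} to both metrics.
\end{proof}

\begin{Rem}
When $n=1$, $\Delta_h$ is a bounded function times $\Delta_g$, and one may take for $W$ the multiplication by this function. Then (2) holds for all $p\in(1,\infty)$, and so do \eqref{E} and Theorem \ref{main}(1).
\end{Rem}

\section{Proof of Theorem \ref{beyond}}

By \eqref{factor} and symmetry,
\begin{equation}\label{L2}
\|Q^h_{\lambda t}P^g_t\|_{2\to2}+\|Q^g_{\lambda t}P^h_t\|_{2\to2}\leq C\lambda^2,\qquad\lambda,t>0 .
\end{equation}
These operators are uniformly bounded on $L^\infty$, so their norm on $L^4$ is at most $C\lambda$. The theorem rests on a small gain over this bound.

\begin{Pro}\label{gain}
Under either hypothesis of Theorem \ref{beyond}, there is $\delta\in(0,1)$ such that
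$$\|Q^h_{\lambda t}P^g_t\|_{4\to4}+\|Q^g_{\lambda t}P^h_t\|_{4\to4}\leq C\lambda^{1+\delta},\qquad0<\lambda\leq1,\ t>0 .$$
\end{Pro}

We postpone its proof and finish that of the theorem.

\begin{proof}[Proof of Theorem \ref{beyond}]
By Proposition \ref{gain} and Fubini's theorem, $\T$ contains $(\frac14,\frac14,1+\delta)$. It also contains $(\frac12,\frac12,2)$, and $(\frac1m,\frac34,0)$ for every $m>1$. Hence it contains the barycenter of these three points,
$$\Big(\frac14+\frac1{3m},\ \frac12,\ 1+\frac\delta3\Big).$$
Choose $\theta\in(0,1)$ such that $\gamma_1=\theta(1+\delta/3)>1$. Combine the last point and $(\frac1m,\frac12,0)$ with weights $\theta$ and $1-\theta$. For large $m$, we obtain $(\frac1{p_1},\frac12,\gamma_1)\in\T$ with $p_1>4$. By convexity and Proposition \ref{convex}(2), $\T$ contains $(\frac1p,\frac12,\gamma_1)$ for all $p\in(1,p_1]$.

Take $s_1\in(1,\gamma_1)$. Proposition \ref{convex}(3) gives one inequality in \eqref{E}. The conclusion of Proposition \ref{gain} is symmetric in $g$ and $h$, so the same argument gives the other.
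\end{proof}

\begin{proof}[Proof of Proposition \ref{gain} under \eqref{DP}]
Both metrics satisfy \eqref{DP}. Integrating \eqref{holder} shows that $v=P^g_tf$ satisfies
$$|v(x)-v(y)|\leq Ct^{-\alpha}\operatorname{dist}(x,y)^\alpha\|f\|_\infty .$$
Since $P^h_{\lambda t}1=1$, \eqref{moment} gives $\|v-P^h_{\lambda t}v\|_\infty\leq C\lambda^\alpha\|f\|_\infty$. Interpolation with \eqref{L2} bounds the first operator, with $\delta=\alpha/2$. The second is treated in the same way.
\end{proof}

In the other case we use a self-improvement argument. It is related in spirit to Widman's hole-filling \cite{W} and to \v Sne\u\i berg's stability theorem \cite{Sn}.

\begin{proof}[Proof of Proposition \ref{gain} under $(\nabla_q)$]
All norms below are taken with respect to $h$.

\step{Step 1: the second operator.}
For $f\in L^2\cap L^q$ and $\phi\in L^2\cap L^{q'}$,
$$\Big|\int_M(Q^g_tP^h_rf)\,\bar\phi\,d\mu_g\Big|=t^2\Big|\int_M\langle dP^h_rf,dP^g_t\phi\rangle_g\,d\mu_g\Big|\leq C\,\frac tr\,\|f\|_q\|\phi\|_{q'} .$$
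Here we used $(\nabla_q)$ for $h$, and $(\nabla_{q'})$ for $g$, which always holds. Define $\eta\in(0,1)$ by $\frac14=\frac\eta2+\frac{1-\eta}q$. Interpolation with \eqref{L2} gives
\begin{equation}\label{easy}
\|Q^g_tP^h_r\|_{4\to4}\leq C(t/r)^{1+\eta},\qquad t,r>0 .
\end{equation}
It remains to bound $Q^h_{\lambda t}P^g_t$. The same method does not apply, because $(\nabla_q)$ is not known for $g$.

\step{Step 2: summability over the scales.}
For $v\in L^4$, put
$$N(v)=\Big(\int_0^\infty\big(t^{-1}\|Q^h_tv\|_4\big)^4\,\frac{dt}t\Big)^{1/4}.$$
We claim that
\begin{equation}\label{N1}
N(P^g_\tau v)\leq C\tau^{-1}\|v\|_4,\qquad\tau>0 .
\end{equation}
Equip $M\times(0,\infty)$ with the measure $d\mu_h\,r^{-5}dr$, and consider the linear map
$$v\longmapsto\big((Q^h_r)^2P^g_\tau v\big)_{r>0}.$$
Its norm on $L^\infty$ is at most $4$. By the spectral theorem and \eqref{W},
$$\int_0^\infty\|(Q^h_r)^2P^g_\tau v\|_2^2\,\frac{dr}{r^5}=c\,\|\Delta_hP^g_\tau v\|_2^2\leq C\tau^{-4}\|v\|_2^2 .$$
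So its norm on $L^4$ is at most $C\tau^{-1}$. On the other hand, the second identity in \eqref{repro} gives, for every $w\in L^4$,
$$t^{-1}\|Q^h_tw\|_4\leq2\int_t^\infty\frac tr\;r^{-1}\|(Q^h_r)^2w\|_4\,\frac{dr}r .$$
By Young's inequality on the multiplicative group $(0,\infty)$,
$$N(w)^4\leq16\int_0^\infty\|(Q^h_r)^2w\|_4^4\,\frac{dr}{r^5}.$$
Taking $w=P^g_\tau v$ proves \eqref{N1}.

By \eqref{repro}, $Q^g_\tau v=2\int_0^\tau P^g_tQ^g_tv\,\frac{dt}t$ in $L^4$. Hence \eqref{N1}, Minkowski's inequality and Fatou's lemma give
\begin{equation}\label{N2}
N(Q^g_\tau v)\leq C\int_0^\tau t^{-1}\|Q^g_tv\|_4\,\frac{dt}t .
\end{equation}

\step{Step 3: the small scales are controlled by the larger ones.}
Multiplying both metrics by the same constant changes none of the constants above. So it suffices to bound $Q^h_\lambda P^g_1$. Let $f\in L^2\cap L^4$ with $\|f\|_4\leq1$, and set
$$u=P^g_1f,\qquad a(t)=t^{-1}\|Q^h_tu\|_4 .$$
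Then $\|u\|_4+\|\Delta_gu\|_4\leq C$, and $N(u)\leq C$ by \eqref{N1}. We show that, for $0<\tau\leq1$,
\begin{equation}\label{hole}
\int_0^\tau a(t)^4\,\frac{dt}t\leq C\Big(a(\tau)^4+\tau^\eta+\int_\tau^1\Big(\frac\tau r\Big)^\eta a(r)^4\,\frac{dr}r\Big).
\end{equation}

Split $u=v+w$, where $v=P^h_\tau u$ and $w=Q^h_\tau u$. By \eqref{swap}, we have $t^{-1}\|Q^h_tv\|_4\leq(t/\tau)\,a(\tau)$. Therefore
$$\Big(\int_0^\tau a(t)^4\,\frac{dt}t\Big)^{1/4}\leq a(\tau)+N(w).$$
To estimate $N(w)$, we decompose $w$ using the other metric:
$$w=P^g_\tau w+Q^g_\tau u-Q^g_\tau v .$$
For the first term, \eqref{N1} gives $N(P^g_\tau w)\leq Ca(\tau)$. For the second, we have $\|Q^g_tu\|_4\leq Ct^2\|\Delta_gu\|_4$, so \eqref{N2} gives $N(Q^g_\tau u)\leq C\tau$. For the third, write
$$v=P^h_1u+2\int_\tau^1P^h_rQ^h_ru\,\frac{dr}r .$$
By \eqref{easy},
$$t^{-1}\|Q^g_tv\|_4\leq Ct^\eta\Big(1+\int_\tau^1r^{-\eta}a(r)\,\frac{dr}r\Big).$$
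Inserting this in \eqref{N2} and adding the three estimates, we obtain
$$N(w)\leq C\Big(a(\tau)+\tau^\eta+\int_\tau^1\Big(\frac\tau r\Big)^\eta a(r)\,\frac{dr}r\Big).$$
Now \eqref{hole} follows from H\"older's inequality, since $\int_\tau^1(\tau/r)^\eta\frac{dr}r\leq1/\eta$.

\step{Step 4: power decay.}
Let $0<\beta\leq\eta/2$ and $0<\tau_0<1$. The integral
$$I=\int_{\tau_0}^1t^{-\beta}a(t)^4\,\frac{dt}t$$
is finite. Integrate \eqref{hole} over $(\tau_0,1)$ against $\tau^{-\beta}\,d\tau/\tau$. By Fubini's theorem, the left side is at least
$$\int_{\tau_0}^1\frac{t^{-\beta}-1}\beta\,a(t)^4\,\frac{dt}t\geq\frac{I-N(u)^4}\beta .$$
Since $\int_0^r(\tau/r)^\eta\tau^{-\beta}\frac{d\tau}\tau\leq2\eta^{-1}r^{-\beta}$, the right side is at most $C_0(I+1)$, where $C_0$ is independent of $f$, $\beta$ and $\tau_0$. Fix $\beta$ so that $C_0\beta\leq\frac12$. Then $I\leq2N(u)^4+1$. Letting $\tau_0\to0$, we get
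\begin{equation}\label{decay}
\int_0^1t^{-\beta}a(t)^4\,\frac{dt}t\leq C .
\end{equation}

Finally, \eqref{swap} gives $Q^h_\lambda=\big(Q^h_\lambda+(\lambda/t)^2P^h_\lambda\big)Q^h_t$. Hence $a(\lambda)\leq6a(t)$ for $\lambda/2\leq t\leq\lambda$. By \eqref{decay}, $a(\lambda)\leq C\lambda^{\beta/4}$ for $\lambda\leq1$. In other words,
$$\|Q^h_\lambda P^g_1\|_{4\to4}\leq C\lambda^{1+\beta/4}.$$
Together with \eqref{easy}, this proves the proposition with $\delta=\beta/4$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

On a Riemannian cone, a small first eigenvalue of the cross-section obstructs \eqref{R} \cite{L}. We produce this obstruction with a K\"ahler cone whose complex structure is that of $\CC^2$, and then insert smoothed copies of the cone into $M$. Fix $p>4$.

\step{Step 1: a K\"ahler cone.}
Let $\sigma_0$ be the round area form on $\mathbb{CP}^1$, of total mass $4\pi$. Its pull-back to $\CC^2\setminus\{0\}$ is $dd^c\log|z|^2$. We omit pull-backs from the notation.

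Let $\zeta$ be an affine coordinate on $\mathbb{CP}^1$ and let $L>0$. Choose a smooth positive area form $\sigma$ of mass $4\pi$ which gives mass at least $\pi$ to each of the sets $\{|\zeta|<e^{-L}\}$ and $\{|\zeta|>e^L\}$. Let $\nu$ be the first positive eigenvalue of the conformal metric with area form $\sigma$. Let $\phi$ be a real eigenfunction, so that $dd^c\phi=-\nu\phi\,\sigma$.

The function $L^{-1}\log|\zeta|$, truncated at $\pm1$, has Dirichlet integral $4\pi/L$. Its squared distance to the constants in $L^2(\sigma)$ is at least $2\pi$. Hence $\nu\leq2/L$. Define $\beta>0$ by $\beta(\beta+1)=\nu$, and take $L$ so large that
\begin{equation}\label{choice}
p(1-2\beta)>4 .
\end{equation}

Since $\sigma$ and $\sigma_0$ have the same mass, $\sigma=\sigma_0+dd^c\psi$ for a smooth function $\psi$. Put
$$\rho=|z|^2e^\psi,\qquad\ell=\log\rho,\qquad\vartheta=d\ell\wedge d^c\ell .$$
Then $dd^c\rho=\rho(\sigma+\vartheta)$. This form is positive, because $\vartheta\geq0$ and $\vartheta$ is positive on the radial complex line, which is the kernel of $\sigma$. Its coefficients are homogeneous of degree $0$. It therefore defines a K\"ahler metric on $\CC^2\setminus\{0\}$ which is bounded above and below by multiples of the Euclidean metric.

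The function $U=\rho^\beta\phi$ satisfies
$$dd^cU=\rho^\beta\Big((\beta-\nu)\phi\,\sigma+\beta^2\phi\,\vartheta+\beta\,(d\ell\wedge d^c\phi+d\phi\wedge d^c\ell)\Big).$$
We have $\sigma^2=\vartheta^2=0$, and the last term has zero wedge product with both $\sigma$ and $\vartheta$. Thus
$$dd^cU\wedge dd^c\rho=\rho^{\beta+1}(\beta^2+\beta-\nu)\,\phi\;\sigma\wedge\vartheta=0,$$
so $U$ is harmonic for the cone metric. It belongs to $W^{1,2}_{\rm loc}(\CC^2)$, and it is a weak solution across the origin because a point has zero capacity. Its gradient is homogeneous of degree $2\beta-1$. By \eqref{choice}, $dU$ is not in $L^p$ on any neighborhood of $0$.

\step{Step 2: the metric $g$.}
Let $m$ be a smooth convex function on $\R$ with $m(x)=|x|$ for $|x|\geq\frac1{10}$. Consider the regularized maximum
$$\mathcal M(x,y)=\tfrac12\big(x+y+m(x-y)\big).$$
For smooth real functions $\varphi_1,\varphi_2$, with $w=\varphi_1-\varphi_2$, we have
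\begin{equation}\label{max}
dd^c\mathcal M(\varphi_1,\varphi_2)=\frac{1+m'(w)}2\,dd^c\varphi_1+\frac{1-m'(w)}2\,dd^c\varphi_2+\frac{m''(w)}2\,dw\wedge d^cw .
\end{equation}
This is a convex combination of $dd^c\varphi_1$ and $dd^c\varphi_2$, plus a non-negative form of size at most $C|dw|^2$.

Fix $0<c<\min e^\psi$, and define on $\CC^2$
$$\rho_1=\mathcal M(\rho,1+c|z|^2),\qquad\rho_j(z)=j^{-2}\rho_1(jz).$$
The functions $\rho_j$ are smooth and positive, and they are uniformly bounded in $C^1$ on the unit ball. They coincide with $\rho$ for $|z|\geq C/j$. By \eqref{max}, the metrics $dd^c\rho_j$ are equivalent to the Euclidean one, uniformly in $j$.

Now write $z=(z',z'')\in\CC^2\times\CC^{n-2}$, and set
$$\psi_j(z)=\tfrac12+\kappa\big(\rho_j(z')+|z''|^2\big).$$
We fix $\kappa>0$ so small that $\frac12\leq\psi_j\leq\frac35$ on the unit ball for all $j$.

Since $M$ is non-compact, it contains a locally finite sequence of disjoint holomorphic charts $B_j\cong\{|z|<1\}$ in which
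$$\omega_h=r_j^2\,dd^c\varphi_j,\qquad\big|\varphi_j-|z|^2\big|\leq\tfrac1{100},\qquad\varphi_j\to|z|^2\ \text{in }C^2,$$
with $r_j>0$. To obtain them, take local potentials at a divergent sequence of points, subtract the pluriharmonic part of their second order Taylor polynomials, make a linear change of coordinates, and dilate. Define
$$\omega_g=r_j^2\,dd^c\mathcal M(\varphi_j,\psi_j)\ \text{ on }B_j,\qquad\omega_g=\omega_h\ \text{ elsewhere}.$$
The function $\mathcal M(\varphi_j,\psi_j)$ equals $\varphi_j$ for $|z|\geq\frac9{10}$, and it equals $\psi_j$ for $|z|\leq\frac12$. So $g$ is a smooth K\"ahler metric. By \eqref{max}, it is equivalent to $h$, and hence complete.

\step{Step 3: failure of the gradient estimate.}
Suppose that $g$ satisfies \eqref{G}. Let $\Delta_j$ be the Laplacian of the product metric $dd^c(\rho_j(z')+|z''|^2)$. Applying \eqref{mult} in $B_j$, with $s=2$ and $t=r_j$, gives
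\begin{equation}\label{local}
\|dv\|_p\leq C\big(\|v\|_p+\|\Delta_jv\|_p\big),\qquad v\in C_0^\infty(\{|z|<\tfrac12\}).
\end{equation}
Here the norms are Euclidean, and $C$ is independent of $j$.

Let $U_j$ be the function on the unit ball of $\CC^2$ which is harmonic for $dd^c\rho_j$ and equals $U$ on the boundary. By the maximum principle and the Dirichlet principle, the sequence $U_j$ is bounded in $L^\infty\cap W^{1,2}$. In divergence form, the coefficients of the equations converge boundedly and almost everywhere to those of the cone. Every weak limit of $U_j$ therefore solves the same Dirichlet problem as $U$. So $U_j\rightharpoonup U$ in $W^{1,2}$.

Take $\chi_1\in C_0^\infty(\{|z'|<\frac14\})$ and $\chi_2\in C_0^\infty(\{|z''|<\frac14\})$, both equal to $1$ near the origin; if $n=2$, take $\chi_2=1$. Put
$$v_j(z)=\chi_1(z')\,\chi_2(z'')\,U_j(z').$$
For large $j$, the metric $dd^c\rho_j$ does not depend on $j$ near the support of $d\chi_1$. By interior estimates, $dU_j$ is uniformly bounded there. Hence $v_j$ and $\Delta_jv_j$ are uniformly bounded. By \eqref{local}, $dU_j$ is bounded in $L^p$ on a fixed neighborhood of $0$. Its weak limit $dU$ then belongs to $L^p$ on this neighborhood, which contradicts Step 1.\qed

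\section{Appendix}

We prove Lemma \ref{obstacle} by penalization, as in \cite{BS} and \cite{CJLL}. For $k\geq1$, let
$$\Theta_k(x)=\max\big(-\lambda,\min(kx,\lambda)\big).$$
The function $x\mapsto kx-\Theta_k(x)$ is $k$-Lipschitz, and its absolute value is $k|x|-|\Theta_k(x)|$. The resolvent $(\Delta+\varepsilon+k)^{-1}$ has norm at most $(k+\varepsilon)^{-1}$ on $L^1$ and on $L^2$. Hence
$$v\longmapsto(\Delta+\varepsilon+k)^{-1}\big(f+kv-\Theta_k(v)\big)$$
is a strict contraction of the real space $L^1\cap L^2$. Let $v_k$ be its fixed point and let $b_k=\Theta_k(v_k)$. Then $f=(\Delta+\varepsilon)v_k+b_k$, and
$$(k+\varepsilon)\|v_k\|_1\leq\|f\|_1+k\|v_k\|_1-\|b_k\|_1 .$$
Thus $\|b_k\|_1\leq\|f\|_1$. Since $|b_k|\leq\lambda$, the sequence $b_k$ is bounded in $L^2$.

Along a subsequence, $b_k$ converges weakly in $L^2$ to a function $b$ with $|b|\leq\lambda$ and $\|b\|_1\leq\|f\|_1$. Then $v_k$ converges weakly in $\D$ to $v=(\Delta+\varepsilon)^{-1}(f-b)$. By Rellich's theorem, we may assume that $v_k\to v$ almost everywhere. On $\{v\neq0\}$ we then have $b_k\to\lambda\operatorname{sgn}v$ almost everywhere, so $|b|=\lambda$ on this set. It follows that $\lambda\,\mu\{v\neq0\}\leq\|f\|_1$.\qed

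\end{document}
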